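# Virasoro constraints and semisimplicity descend to symplectic quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the validity of the Virasoro conjecture for a smooth projective variety, in all genera, depends only on its class in the Grothendieck ring of varieties modulo $\mathbb L-1$. It holds for a blow-up if and only if it holds for the base and the centre. It holds for a variety with a torus action if and only if it holds for the fixed locus. Both the Virasoro constraints and generic semisimplicity of quantum cohomology pass to free GIT quotients by special groups. Every smooth projective quotient of a vector space by a connected reductive group acting freely on the semistable locus has both properties. This includes the moduli spaces of representations of acyclic quivers in the coprime case.

## 1. Introduction

The symplectic vortex equations were introduced to understand the Gromov–Witten theory of a quotient $X/\!/G$ in terms of $X$ [CGS]. Wehrheim [W] computes the genus-zero vortex invariants of a linear torus action by Jeffrey–Kirwan wall-crossing. We prove a wall-crossing theorem valid in every genus, and apply it to nonabelian groups and arbitrary projective $X$.

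We consider two properties of a smooth complex projective variety. Curve classes are taken modulo torsion throughout.

* **(Vir)** The total descendant potential satisfies the Virasoro constraints, in all genera and for all insertions, including odd ones. The operators use the Hodge grading, as in [Ge].
* **(SS)** All cohomology has type $(p,p)$, and the big quantum cohomology is generically semisimple. (The first condition follows from the second [HMT].)

### Previous results

Property (Vir) is known for a point [Ko], for curves [OP], for varieties with $c_1=0$ and $H^1=0$ [Ge], and under (SS) [G1, Te]. A toric bundle built from line bundles satisfies it if and only if its base does [CGT]. Two recent preprints prove it for complete intersections in projective space, treating certain blow-ups along the way [O2], and show that it passes from a base to any projectivized vector bundle [O1].

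Property (SS) is known for toric manifolds [I1] and flag varieties [LLYZ]. Its behaviour under blow-ups and projective bundles follows from [I3, IK]. For quiver moduli it is predicted by conjectures of Dubrovin and Schofield and known in special cases such as [Me]. Their *small* quantum cohomology need not be semisimple [B+].

### New results

Let $P$ denote either property. Let $G$ be a connected reductive group.

**Theorem A.** *Let $V$ be a representation of $G$ with $\mathbb C[V]^G=\mathbb C$. Let $\theta$ be a character such that $G$ acts freely on $V^{ss}(\theta)$. Then $V/\!/_\theta G$ satisfies (SS) and (Vir).*

These quotients are the nonabelian analogues of the toric manifolds in [W]. By [Te], their Gromov–Witten theory in every genus is therefore determined by genus zero.

**Theorem B.** *Let $G$ act on a smooth projective variety $X$ with an ample linearization. Suppose that $G$ acts freely on $X^{ss}$ and that $X^{ss}\to X/\!/G$ is Zariski locally trivial. If $X$ satisfies $P$, so does $X/\!/G$.*

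Local triviality is automatic for special groups, such as tori and products of groups $GL_n$, $SL_n$, $Sp_{2n}$.

**Theorem C.** *There is an additive homomorphism*
$$\delta_P:K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L-1)\longrightarrow\mathbb Z$$
*such that $\delta_P(X)\ge0$ for every smooth projective $X$, with equality if and only if $X$ satisfies $P$.*

**Corollary D.** *For smooth projective varieties:*

1. *If $Z\subset X$ has codimension at least two, then $\mathrm{Bl}_ZX$ satisfies $P$ if and only if $X$ and $Z$ do.*
2. *A variety with a torus action satisfies $P$ if and only if all its fixed components do.*
3. *A Zariski locally trivial bundle of flag varieties satisfies $P$ if and only if its base does.*
4. *Property (Vir) is a birational invariant in dimension at most three. It holds for all rational threefolds.*
5. *If (Vir) holds for all rational varieties, it holds for all varieties.*

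For (SS), Theorem C can also be deduced from [I3, IK, Bi]. Its main novelty is the all-genus case (Vir).

We define $\delta_P$ on smooth projective varieties in §2. The central result is then the following.

**Theorem E (sum rule).** *Let $\mathbb C^*$ act on a smooth projective variety. For a fixed component $F$, let $w_F$ be the sum of the weights of its normal bundle. Then*
$$\sum_F w_F\,\delta_P(F)=0.$$

The number $\delta_P(F)$ is the total rank of the "bad" blocks of the quantum cohomology of $F$. We show that the bad blocks of all fixed components correspond to a Galois-stable set of eigenvalues of the Seidel operator. The product of these eigenvalues is a unit, so its degree in the equivariant parameter is zero. That degree is the sum above.

**Credit.** Counting blocks follows the atom theory of [KKPY]. Section 3 extends the localization argument of [G1, CGT, O1] to arbitrary actions, where orbits may break in families. Two ideas are from [O1]: cancelling the equivariant derivative in the grading by a blockwise logarithm of the shift operator, and transporting blockwise constraints using the ancestor dimension bound. There they are applied to the explicit spectral cover of a projective bundle. Our norm argument needs no knowledge of the cover. We use no theorem of [O1] or [O2].

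## 2. The defect $\delta_P$

Koszul signs are suppressed, and all operators are even.

### 2.1 Potentials and symmetries

Let $H$ be a finite-dimensional super vector space over a field $K\supset\mathbb C$, with a perfect even supersymmetric pairing $\eta$ and an even base vector $v$. Give $H((z))$ the symplectic form $\operatorname{Res}\eta(f(-z),g(z))\,dz$.

A *potential* is a series $\mathcal A=\exp\sum_g\hbar^{g-1}F_g(t)$ in $t=\sum_{k\ge0}t_kz^k$, taken up to a factor independent of $t$, such that every monomial $t_{k_1}\cdots t_{k_n}$ of $F_g$ satisfies
$$\sum_i(k_i-1)\le 3g-3.\tag{1}$$
Ancestor potentials, with $v=1$, are examples.

An operator $L$ on $H((z))$ is *admissible* if it is $K$-linear, infinitesimally symplectic, and maps $z^jH[[z]]$ into $z^{j-1}H[[z]]$ for every $j$. Let $\widehat L$ be its quantization [G1] in the coordinate $q=t-zv$. We call $L$ a *symmetry* of $\mathcal A$ if $\mathcal A^{-1}\widehat L\mathcal A$ is independent of $t$. This condition is unaffected by field extensions, and by multiplying $\eta$ and $\hbar$ by the same scalar.

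The bound (1) gives the following finiteness property.

**(Fin)** Fix a monomial in $\hbar,t_0,t_2,t_3,\dots$. Its coefficient in $\mathcal A^{-1}\widehat L\mathcal A$, a power series in $t_1$, involves only a fixed finite set of matrix entries of $L$.

Let $A(z):H\to H'$ be an invertible power series that is symplectic, meaning $\eta'(A(-z)a,A(z)b)=\eta(a,b)$. For a potential $\mathcal A'$ on $H'$, let $A^*\mathcal A'$ be Givental's sum over stable graphs [G1, PPZ]. Its vertices are given by $\mathcal A'$. Its legs, extra legs and edges carry, respectively,
$$A(\psi)t(\psi),\qquad \psi\,(v'-A(\psi)v),\qquad \frac{\eta'^{-1}-(A(\psi)\otimes A(\psi'))\eta^{-1}}{\psi+\psi'}.\tag{2}$$

**Lemma 1.** *Suppose these data are defined over a complete local domain $R\subset K$, and $A(0)v\equiv v'$ modulo its maximal ideal. An admissible $L$ over $K$ is a symmetry of $\mathcal A'$ if and only if $A^{-1}LA$ is a symmetry of $A^*\mathcal A'$.*

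*Proof.* If $A(0)v=v'$, the graph sum is the action of the quantization of $A^{-1}$. The assertion is then the covariance of quantization up to scalars [G1].

In general, the graph sum first changes the base vector of $\mathcal A'$ to $A(0)v$, by the substitution $t_1\mapsto t_1+v'-A(0)v$. This is an automorphism of $R[[t_1]]$, hence of the subring $K\otimes_RR[[t_1]]$ of $K[[t_1]]$. By (Fin), the coefficients of $\mathcal A'^{-1}\widehat L\mathcal A'$ lie in this subring. The substitution preserves (1) and the coordinate $q$, so it does not change the symmetries. ∎

### 2.2 Blocks

Let $X$ be connected, $H=H^*(X,\mathbb C)$ and $H^\Delta=\bigoplus_pH^{p,p}$. Choose a Hodge-homogeneous basis $\phi_a$, with dual basis $\phi^a$. The index $i$ runs over basis elements of type $(p_i,p_i)$. Put $\tau=\sum\tau_i\phi_i$ and $\Lambda_X=\mathbb C[[Q,\tau]]$.

Write $\langle\!\langle\cdots\rangle\!\rangle$ for genus-zero correlators with background $\tau$, and define
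$$M_\tau(z)\gamma=\gamma+\sum_a\Big\langle\!\Big\langle\gamma,\frac{\phi_a}{-z-\psi}\Big\rangle\!\Big\rangle\phi^a .$$
This operator is symplectic. For divisor classes $\alpha$ it satisfies
$$z\,\partial_{\tau_i}M=-M(\phi_i\star),\qquad z\,(\alpha Q\partial_Q)M=\alpha M-M(\alpha\star).\tag{3}$$

Let $\mu=p-\frac12\dim X$ on $H^{p,q}$, and set
$$l_0=z\partial_z+\tfrac12+\mu+c_1(X)/z,\qquad l_k=z^{-1}(zl_0)^{k+1}\quad(k\ge-1).$$
The Virasoro operators $L_k$ are the $\widehat l_k$, with the constant in $L_0$ that makes the Virasoro relations hold. Homogeneity and (3) give
$$\Theta:=M^{-1}(zl_0)M=E\star+\,z(z\partial_z+\tfrac12+\mu),\qquad E=c_1(X)+\sum(1-p_i)\tau_i\phi_i .$$

Let $\Lambda_X^0\subset\Lambda_X$ be the subring of series that depend on the $H^{1,1}$-part $\tau^{(1)}$ of $\tau$ only through $Q^\beta e^{\tau^{(1)}\cdot\beta}$. By the divisor equation, $\star$, $\Theta$ and the ancestor potential $\mathcal A^X_\tau$ are defined over $\Lambda_X^0$. Let $K_X$ be an algebraic closure of its fraction field.

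A *block* of $X$ is a primitive idempotent $e$ of the commutative algebra $(H^\Delta\otimes K_X,\star)$. It has a character $\chi_e$ and a *rank* $r_e=\dim(e\star H_{K_X})$, where even and odd dimensions both count positively.

**Lemma 2.** *The eigenvalues $u_e=\chi_e(E)$ are distinct.*

*Proof.* The operator $\partial_{\tau_i}-z^{-1}\phi_i\star$ commutes with $\Theta$. Hence $\partial_{\tau_i}(E\star)=\phi_i\star+[\phi_i\star,\mu]$. Differentiate $r_eu_e=\operatorname{tr}(E\star e\star)$. The derivative of the projector $e\star$ is off-diagonal, so it contributes no trace. The commutator contributes none either. Thus $\partial_{\tau_i}u_e=\chi_e(\phi_i)$, and $u_e$ determines $e$. ∎

On each quotient $z^jH[[z]]/z^{j+1}H[[z]]$, the operator $\Theta$ acts as $E\star$. Choose polynomials $f_N$ with $f_N\equiv\delta_{ee'}$ modulo $(x-u_{e'})^N$ for all $e'$. Then $f_N(\Theta)$ converges $z$-adically to a projector $P_e$ commuting with $\Theta$, and $\sum_eP_e=1$.

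Since $[z^{-1},f_N(\Theta)]=f_N'(\Theta)\to0$, this projector commutes with $z$. It is therefore a matrix power series, $P_e=e\star+\,O(z)$.

**Definition.** A block is *SS-good* if $r_e=1$. It is *Vir-good* if $z^{-1}\Theta^mP_e$ is a symmetry of $\mathcal A^X_\tau$ for all $m\ge0$. Let $\delta_P(X)$ be the sum of the ranks of the blocks that are not $P$-good. For disconnected $X$, sum over components.

**Lemma 3.** *$X$ satisfies $P$ if and only if $\delta_P(X)=0$.*

*Proof.* For (SS) this is immediate.

For (Vir), the descendant potential $\mathcal D_X$ equals $\widehat M_\tau\mathcal A_\tau^X$ up to a scalar [KM, G1]. So all $z^{-1}\Theta^m$ are symmetries of $\mathcal A^X_\tau$ exactly when each $L_k\mathcal D_X$ is a scalar multiple of $\mathcal D_X$. Such scalars must vanish, because every $L_k$ is a multiple of a commutator of Virasoro operators.

If all $z^{-1}\Theta^m$ are symmetries, then so are the $z^{-1}\Theta^mf_N(\Theta)$, and by (Fin) so are their limits. The converse follows by summing over $e$. ∎

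## 3. Localization of the ancestor potential

Let $T=\mathbb C^*$ act on a connected smooth projective $X$, with equivariant parameter $\lambda$ of Hodge type $(1,1)$. Now $\phi_a$ denotes a Hodge-homogeneous $\mathbb C[\lambda]$-basis of $H_T^*(X)$, and $\tau=\sum\tau_i\phi_i$ as before. Write $M^X$ and $\mathcal A^X$ for the equivariant objects.

Put $k_0=\mathbb C((\lambda^{-1}))$ and $B=k_0[[Q,\tau]]$. Over $k_0$, restriction identifies $H_T^*(X)$ with $H=\bigoplus_FH^*(F)$, carrying the pairing $\eta(a,b)=\sum_F\int_Fab/e_T(N_F)$. The coefficients of $M^X$ are rational in $(\lambda,z)$, and we expand them at $z=0$.

The superscript "tw" denotes the theory of $X^T$ twisted by the inverse equivariant Euler class of its normal bundle.

**Proposition 4.** *There are $y\in H^\Delta(X^T)\otimes B$ and a symplectic power series $A_{\rm loc}(z)$ over $B$, with $y\equiv\tau|_{X^T}$ and $A_{\rm loc}\equiv1$ modulo $Q$, such that*
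$$M^X=M_y^{\rm tw}A_{\rm loc},\qquad \mathcal A^X=A_{\rm loc}^*\prod_F\mathcal A^{F,\rm tw}_{y_F}.$$

*Proof.* We use virtual localization [GP].

*Cutting.* Call a component of a $T$-fixed stable map *moving* if it is not mapped into $X^T$. It is rational with at most two special points, and its tangent weights there are nonzero. A *core* is a connected component of the union of the remaining components.

A node between a core and a moving component has nonzero smoothing weight. It therefore persists throughout its component of the fixed locus. We cut only at such nodes. Nodes between two moving components, which may be smoothable, are never cut.

Apply localization to the equivariant splitting axiom at a cut node. The Gysin pullback to the boundary is multiplication by $-\psi-\psi'$, which is invertible. Hence the contribution of the fixed locus is the product of the contributions of the pieces, contracted with $\eta^{-1}/(-\psi-\psi')$ at each cut node. A core contributes the twisted virtual class.

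*Genus zero.* Underline a marking to retain only the fixed loci on which it lies on a moving component. Define power series in $z,z'$ by
$$\mathsf T(z)=\tau+\sum\Big\langle\!\Big\langle\underline{\tfrac{\phi_a}{-z-\psi}}\Big\rangle\!\Big\rangle\phi^a,\qquad 
\mathsf L(z)\gamma=\gamma+\sum\Big\langle\!\Big\langle\gamma,\underline{\tfrac{\phi_a}{-z-\psi}}\Big\rangle\!\Big\rangle\phi^a,$$
$$\mathsf E(z,z')=\sum\Big\langle\!\Big\langle\underline{\tfrac{\phi_a}{-z-\psi}},\underline{\tfrac{\phi_b}{-z'-\psi}}\Big\rangle\!\Big\rangle\phi^a\otimes\phi^b .$$
At a marking on a core, $\psi$ is nilpotent, so only negative powers of $z$ occur. The string equation and the standard two-point identity therefore give
$$\mathsf T-z=[-zM^X1]_+,\qquad \mathsf L=[M^X]_+,\qquad 
\mathsf E=\Big[\frac{\eta^{-1}-(M^X(z)\otimes M^X(z'))\eta^{-1}}{z+z'}\Big]_{+},\tag{4}$$
where $[\ ]_+$ retains the terms nonnegative in every loop variable.

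Now cut around the core carrying the descendant marking. The polar parts of $-zM^X1$ and $M^X\gamma$ become
$$\sum\Big\langle\!\Big\langle\tfrac{\phi_a}{-z-\psi}\Big\rangle\!\Big\rangle^{\rm tw}_{\mathsf T}\phi^a
\qquad\text{and}\qquad
\sum\Big\langle\!\Big\langle\mathsf L(\psi)\gamma,\tfrac{\phi_a}{-z-\psi}\Big\rangle\!\Big\rangle^{\rm tw}_{\mathsf T}\phi^a,$$
with descendant background $\mathsf T(\psi)$. Thus $-zM^X1$ lies on the twisted Givental cone, and $M^X\gamma$ is tangent to the cone there.

This tangent space is $M_y^{\rm tw}H[[z]]$ for a unique $y$ with coefficients in the maximal ideal [G2, CG]. Uniqueness and the grading by $p-q$ show that $y\in H^\Delta$. Put $C=(M_y^{\rm tw})^{-1}$. Then $A_{\rm loc}:=CM^X$ is a symplectic power series. Modulo $Q$ there are no moving components, which gives the two congruences.

The operator $C=1+O(z^{-1})$ preserves polar parts. Also, $((C\otimes C)\eta^{-1}-\eta^{-1})/(z+z')$ has only negative powers. So (4) yields
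$$[C\mathsf L]_+=A_{\rm loc},\qquad [C(\mathsf T-y)]_+=z(1-A_{\rm loc}1),\qquad
[(C\otimes C)\mathsf E]_+=\frac{\eta^{-1}-(A_{\rm loc}\otimes A_{\rm loc})\eta^{-1}}{z+z'}.\tag{5}$$
The middle identity uses $[C(y-z)]_+=-z$.

*All genera.* Consider an ancestor invariant with $2g-2+n>0$. Call a core *essential* if stabilization to $\overline{\mathcal M}_{g,n}$ does not contract it to a point. Each connected piece of the complement of the essential cores is contracted, so it is a tree of one of three kinds:

* a tail, with one attaching node and no retained marking;
* a leg, with one attaching node and one retained marking;
* an edge, with two attaching nodes and no retained marking.

The essential cores are the vertices of a stable graph. Conversely, gluing such data along any stable graph recovers its vertices as the essential cores. Hence $\mathcal A^X$ is a sum over stable graphs with twisted descendant vertices, background $\mathsf T$, legs $\mathsf L$ and edges $\mathsf E$. Markings lying directly on essential cores account for the first terms of $\mathsf T$ and $\mathsf L$.

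At each vertex write $\mathsf T=y+(\mathsf T-y)$. The Kontsevich–Manin comparison [KM; CG, Appendix 2] replaces each descendant insertion $f(\psi)$ by the ancestor insertion $[Cf]_+$ at background $y$. By (5), the extra insertions are divisible by $\psi$. Their product therefore kills the difference between the other cotangent classes and their pullbacks under forgetting the extra points. Comparing (5) with (2) finishes the proof. ∎

### Removing the twist

Fix $F$, of codimension $c_F$. Write the equivariant Chern roots of $N_F$ as $x_j=\rho_j+w_j\lambda$.

Let "mod" denote the twist by $\prod_j(1+\rho_j/w_j\lambda)^{-1}$. The "tw" theory is obtained from it by rescaling $\eta$ and $\hbar$ by a common factor and substituting
$$Q^\beta\longmapsto Q^{i_*\beta}\prod_w(w\lambda)^{-c_1(N_{F,w})\cdot\beta},\tag{6}$$
where $N_{F,w}$ is the summand of weight $w$. Set
$$\log\Gamma_F=\sum_j\Big[\frac1z\int_0^{\rho_j}\log\Big(1+\frac u{w_j\lambda}\Big)du-\frac12\log\Big(1+\frac{\rho_j}{w_j\lambda}\Big)+\sum_{m\ge1}\frac{B_{2m}}{2m(2m-1)}\Big(\frac z{x_j}\Big)^{2m-1}\Big],$$
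where the $B_{2m}$ are Bernoulli numbers.

Quantum Riemann–Roch [CG] says that $\Gamma_F$ maps the modified cone to the untwisted cone, and that $\widehat\Gamma_F$ relates the descendant potentials up to a scalar. Over $R_F=\mathbb C[[\lambda^{-1},Q_F,y_F]]$ we obtain
$$\Gamma_FM^{\rm mod}_{y_F}=M^F_{\sigma_F}A_F,\qquad \mathcal A^{\rm mod}_{y_F}=A_F^*\mathcal A^F_{\sigma_F},\tag{7}$$
for a unique $\sigma_F\in H^\Delta(F)\otimes R_F$ vanishing at the origin and a symplectic power series $A_F$.

The first identity compares tangent spaces. The second follows by quantizing the first and using $\mathcal D\propto\widehat M\mathcal A$. All four operators are congruent to $1$ modulo the maximal ideal, so their quantizations compose up to scalars.

At $Q_F=0$ we have $M_\sigma=e^{-\sigma/z}$. Hence
$$\sigma_F\equiv y_F+\sigma_F^0\pmod{Q_F},\tag{8}$$
where $\sigma_F^0\in\lambda^{-1}H^{>0}(F)[\lambda^{-1}]$.

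Although $i_*$ may identify curve classes, no information is lost. Define $R_F^0\subset R_F$ in the same way as $\Lambda_F^0\subset\Lambda_F$.

**Lemma 5.** *The substitutions above give injections $\Lambda_F^0\hookrightarrow R_F^0\hookrightarrow B$, and $A_F$ is defined over $R_F^0$.*

*Proof.* By the divisor equation and uniqueness in (7), both $\sigma_F-y_F^{(1)}$ and $A_F$ are defined over $R_F^0$. By (8), $(\lambda^{-1},Q_F,\sigma_F)$ are formal coordinates on $R_F$. This gives the first injection.

For the second, use $y$ instead of $\tau$ as coordinates on $B$. Only finitely many effective $\beta$ have a given image $i_*\beta$. Their exponentials $e^{y_F^{(1)}\cdot\beta}$ are linearly independent over series in the other coordinates. ∎

Put $\Gamma=\bigoplus\Gamma_F$, $M_\sigma=\bigoplus M^F_{\sigma_F}$ and $A=(\bigoplus A_F)A_{\rm loc}$. Then
$$\Gamma M^X=M_\sigma A\tag{9}$$
over $k_0((z))[[Q,\tau]]$. Applying Lemma 1 over $R_F^0$ and over $B$ gives the following, over any field containing $B$.

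**(Sym)** An admissible operator $L$ on the summand of $F$, extended by zero, is a symmetry of $\mathcal A^F_{\sigma_F}$ if and only if $A^{-1}LA$ is a symmetry of $\mathcal A^X$.

## 4. Proof of the sum rule

### 4.1 Fields

Introduce independent variables $\xi_i,\xi_i',\epsilon$. Let $\mathbb C(Q)$ be the fraction field of the group ring of $H_2(X,\mathbb Z)/\text{torsion}$. Put
$$C_0=\mathbb C(Q,\xi,\xi'),\qquad k_1=\overline{k_0(Q,\xi,\xi')},\qquad \mathbb K=\bigcup_Nk_1((\epsilon^{1/N})),$$
$$\mathcal O=C_0[\lambda][[\epsilon]][\epsilon^{-1}],\qquad k=\operatorname{Frac}\mathcal O\subset\mathbb K .$$
The field $\mathbb K$ is algebraically closed. The domain $\mathcal O$ is regular, hence integrally closed. The derivation $\partial_\lambda$ acts coefficientwise on $\mathbb K$, kills $Q,\xi,\xi',\epsilon$, and preserves $k$.

Fix an ample integral class $\omega$, and embed $B$ in $\mathbb K$ by
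$$Q^\beta\mapsto\epsilon^{\omega\cdot\beta}Q^\beta,\qquad \tau_i\mapsto\epsilon(\xi_i+\lambda\xi_i').\tag{10}$$
This substitution is understood from now on.

By Lemma 5 we may embed each $K_F$ in $\mathbb K$. The blocks of all the $F$, with their ranks, projectors and goodness, can thus be read over $\mathbb K$. The pairing and the potential $\mathcal A^X$ are defined over the smaller field $k$.

### 4.2 Two operators defined over $k$

For $w>0$, put $(x)_w=\prod_{c=0}^{w-1}(x+cz)$ and $(x)_{-w}=\prod_{c=1}^{w}(x-cz)^{-1}$. We use the following theorem of Iritani [I2, §3; I3, §2]. Our $z$ is his $-z$.

> There are classes $d_F\in H_2(X,\mathbb Z)$ with the following property. Let $\mathcal S$ act on the summand of $F$ by $Q^{d_F}\prod_j(x_j)_{w_j}\,e^{z\partial_\lambda}$. For formal $\tau\in H_T^*(X)$, both $\mathbb S=(M^X)^{-1}\mathcal SM^X$ and $\mathbb S^{-1}$ preserve $H_T^*(X)[z][[Q,\tau]]$, up to multiplication by a Novikov monomial.

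Here the coordinates of $\tau$ in a $\mathbb C$-basis of $H^*_T(X)$ are held fixed by the shift, as in (10).

Consequently $\mathbb S$ is a power series in $z$ whose coefficients are matrix differential operators in $\lambda$ over $k$. Its constant term $S$, written in the basis $\phi_a$, is an invertible matrix over $\mathcal O$.

Next, define $\mathfrak g$ on $f(\lambda,z)\phi_a$, for $\phi_a$ of first Hodge degree $p_a$, by
$$\mathfrak g=z\partial_z+\lambda\partial_\lambda+p_a+\tfrac12(1-\dim X).$$
Equivariant homogeneity and (3) give
$$\Theta^X:=(M^X)^{-1}\big(z\mathfrak g+c_1^T(X)\big)M^X=z\mathfrak g+E^X\star,$$
where $E^X=c_1^T(X)+\epsilon\sum_i((1-p_i)\xi_i-p_i\lambda\xi_i')\phi_i$. So $\Theta^X$ is also defined over $k$.

### 4.3 Their form at a fixed component

On the summand of $F$, put
$$D_0=z\partial_\lambda+\frac{c_1(N_F)}\lambda-\frac{c_Fz}{2\lambda}.$$
By (3), (6) and the chain rule,
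$$D:=M_\sigma^{-1}D_0M_\sigma=z\partial_\lambda+b\star-\frac{c_Fz}{2\lambda},\qquad b=\frac{c_1(N_F)}\lambda-\partial_\lambda\sigma_F .\tag{11}$$
Here $\star$ is the untwisted product of $F$ at $\sigma_F$. By (8), $b\star$ is nilpotent modulo $\epsilon$. Hence $b_e:=\chi_e(b)$ has positive $\epsilon$-order for every block $e$ of $F$.

The operator $z^{-1}D_0$ commutes with $z$ and with $l_0^F$. So $z^{-1}D$ commutes with the operator $\Theta_F$ of §2.2. It follows that
$$[z^{-1}D,f_N(\Theta_F)]=(\partial_\lambda f_N)(\Theta_F).$$
The right side tends to zero, because $\partial_\lambda f_N$ is divisible by every $(x-u_{e'})^{N-1}$. Thus $D$ commutes with $P_e$.

On this summand, $z\mathfrak g+c_1^T(X)=zl_0^F+\lambda(D_0+w_F)$. This operator commutes with $\Gamma_F$, which is homogeneous of degree zero. By (9),
$$A\Theta^XA^{-1}=\bigoplus_F\big(\Theta_F+\lambda(D+w_F)\big).\tag{12}$$

For a scalar $\ell$, define
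$$U_\ell(n)=\exp\sum_{j\ge1}\frac{n^{j+1}z^j\,\partial_\lambda^j\ell}{(j+1)!}=1+O(n^2).$$
If $D'$ is $z\partial_\lambda$ plus a matrix, then
$$e^{n(\ell+D')}=e^{n\ell}\,U_\ell(n)\,e^{nD'}.\tag{13}$$
To check this, differentiate in $n$ and use $e^{nD'}\ell=\ell(\lambda+nz)e^{nD'}$.

The Stirling series
$$g(x)=\frac{x\log x-x}z-\frac{\log x}2+\sum_{m\ge1}\frac{B_{2m}}{2m(2m-1)}\Big(\frac zx\Big)^{2m-1}$$
satisfies $e^{g(x+wz)-g(x)}=(x)_w$. We have $\log\Gamma_F=\sum_jg(x_j)-\Psi$, where
$$z\partial_\lambda\Psi=\ell_F+\frac{c_1(N_F)}\lambda-\frac{c_Fz}{2\lambda},\qquad \ell_F=\sum_jw_j\log(w_j\lambda).$$
Before substituting (10), this gives
$$\Gamma_F\mathcal S^n\Gamma_F^{-1}=Q^{nd_F}e^{\Psi(\lambda+nz)-\Psi(\lambda)}e^{nz\partial_\lambda}.$$
Using (9), (11) and (13), we obtain for integers $n\ge0$
$$A\mathbb S^nA^{-1}=\bigoplus_F\kappa_F^n\,U_{\ell_F}(n)\,e^{nD},\qquad 
\kappa_F=\epsilon^{\omega\cdot d_F}Q^{d_F}\Big(\prod_jw_j^{w_j}\Big)\lambda^{w_F}.\tag{14}$$
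No logarithms remain, since $U_{\ell_F}$ involves only derivatives of $\ell_F$. Each $z$-coefficient of $e^{nD}$ converges $\epsilon$-adically, because $b\star$ is nilpotent modulo $\epsilon$.

### 4.4 Recovering the blocks from the shift operator

Put $Y_e=(D-b_e)P_e$. It is nilpotent modulo $z$, so every $z$-coefficient of $e^{nY_e}$ is polynomial in $n$. Applying (13) with $\ell=b_e$ turns (14) into
$$\mathbb S^n=\sum_es_e^n\,p_e(n),\tag{15}$$
where $e$ runs over the blocks of all fixed components, and
$$s_e=\kappa_F\exp(b_e),\qquad p_e(n)=A^{-1}U_{\ell_F}(n)U_{b_e}(n)e^{nY_e}P_eA .$$
Every $z$-coefficient of $p_e(n)$ is polynomial in $n$. Moreover
$$p_e(0)=A^{-1}P_eA,\qquad p_e'(0)=A^{-1}Y_eA.$$
By (12),
$$\Xi_e:=\Theta^Xp_e(0)-\lambda p_e'(0)=A^{-1}\big(\Theta_F+\lambda(b_e+w_F)\big)P_eA .$$
The derivative $\partial_\lambda$ has cancelled. Adding a scalar to $\Theta_F$ does not change the span of its powers, so (Sym) gives:
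$$e\text{ is Vir-good}\iff z^{-1}\Xi_e^m\,p_e(0)\text{ is a symmetry of }\mathcal A^X\text{ for all }m\ge0.\tag{16}$$

**Lemma 6.** *The $s_e$ are pairwise distinct.*

*Proof.* Let $\partial_i'$ be differentiation in $\xi_i'$ with $k_0$, $Q$, $\epsilon$ and all $\xi_j+\lambda\xi_j'$ held fixed. It kills $\kappa_F$ and the image of $B$, hence also everything algebraic over that image. By (10) and (11),
$$s_e^{-1}\partial_i's_e=-\epsilon\,\chi_e(\partial\sigma_F/\partial\tau_i).$$
By Proposition 4 and (8), the vectors $(\partial\sigma_F/\partial\tau_i)_F$ form a basis of $\bigoplus_FH^\Delta(F)\otimes\mathbb K$. So $s_e$ determines $\chi_e$ as a character of this direct sum. ∎

Reducing (15) modulo $z$ now shows that the $s_e$ are the eigenvalues of $S$, with algebraic multiplicities $r_e$. In particular they lie in the algebraic closure $\bar k$ of $k$ in $\mathbb K$.

**Lemma 7.** *The set of $s_e$ for which $e$ is not $P$-good is stable under $\operatorname{Gal}(\bar k/k)$. Conjugate eigenvalues have equal rank.*

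*Proof.* The characteristic polynomial of $S$ is defined over $k$. This proves the assertion about ranks, and with it the case (SS).

For (Vir), take any matrix entry of the coefficient of $z^j\partial_\lambda^m$ in (15). It is a sequence in $k$, written as a finite linear combination of the sequences $n^as_e^n$. Since the $s_e$ are distinct and nonzero, the confluent Vandermonde matrix is invertible. So the coefficients of this combination are unique and lie in $\bar k$.

Let $\gamma\in\operatorname{Gal}(\bar k/k)$ send $s_e$ to $s_{e'}$. Uniqueness gives $\gamma p_e=p_{e'}$. Since $\gamma$ commutes with $\partial_\lambda$ and fixes $\Theta^X$, it sends $\Xi_e$ to $\Xi_{e'}$. It also fixes $\eta$ and $\mathcal A^X$. By (Fin), it carries condition (16) for $e$ to condition (16) for $e'$. ∎

### 4.5 The norm

By Lemma 7, the product
$$\Pi=\prod_{e\text{ not }P\text{-good}}s_e^{\,r_e}$$
lies in $k$. Since $S$ is invertible over $\mathcal O$, both $\Pi$ and $\Pi^{-1}$ are integral over $\mathcal O$. Hence $\Pi$ is a unit of $\mathcal O$.

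The lowest $\epsilon$-coefficient of $\Pi$ is therefore a unit of $C_0[\lambda]$, so it is independent of $\lambda$. But $s_e=\kappa_F\exp(b_e)$ with $b_e$ of positive order. By (14), that coefficient is a nonzero element of $C_0$ times
$$\lambda^{\sum_Fw_F\delta_P(F)}.$$
The exponent must vanish. This proves Theorem E. ∎

## 5. Proof of Theorem C and Corollary D

Write $\delta=\delta_P$.

Let $\mathcal V\to X$ be a vector bundle of rank $r$, and scale $\mathcal V$ inside $\mathbb P(\mathcal V\oplus\mathcal O_X)$. The fixed components are $X$ and $\mathbb P(\mathcal V)$, with weight sums $r$ and $-1$. Theorem E gives
$$\delta(\mathbb P(\mathcal V))=r\,\delta(X).\tag{17}$$

Let $Z\subset X$ be smooth of codimension $r\ge2$. The standard action on $\mathbb P^1$ lifts to $\mathrm{Bl}_{Z\times0}(X\times\mathbb P^1)$, the master space used in [I3]. Its fixed loci are $\mathrm{Bl}_ZX$, $X$ and $Z$, with weight sums $1$, $-1$ and $1-r$. Hence
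$$\delta(\mathrm{Bl}_ZX)=\delta(X)+(r-1)\,\delta(Z).\tag{18}$$

By Bittner's theorem [Bi], the group $K_0(\mathrm{Var}_{\mathbb C})$ is generated by smooth projective varieties, subject only to $[\emptyset]=0$ and
$$[\mathrm{Bl}_ZX]-[\mathbb P(N_{Z/X})]=[X]-[Z].$$
By (17) and (18), $\delta$ respects these relations. Since $\delta(X\times\mathbb P^1)=2\delta(X)$, it kills the ideal $(\mathbb L-1)$. With Lemma 3, this proves Theorem C.

We turn to Corollary D.

1. This follows from (18) and $\delta\ge0$.
2. The Białynicki-Birula decomposition [BB] for a generic cocharacter gives $\delta(X)=\sum_F\delta(F)$.
3. The defect of the total space is that of the base times the number of Bruhat cells of the fibre.
4. Points and curves satisfy (Vir) [Ko, OP]. Apply (18) and weak factorization [AKMW]. Finally, $\delta(\mathbb P^n)=(n+1)\delta(\mathrm{pt})=0$.
5. Embed a given $Z$ in some $\mathbb P^n$ with codimension at least two, and apply part 1 to $\mathrm{Bl}_Z\mathbb P^n$. ∎

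## 6. Quotients

We now prove a Jeffrey–Kirwan localization theorem in $\overline K_0=K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L-1)$. Working there avoids the Gromov–Witten theory of the orbifolds met in intermediate chambers. From now on $T$ is a maximal torus of $G$.

Every $T$-variety $U$ has a finite partition into invariant locally closed pieces $U_i\times T/H_i$, with trivial action on $U_i$ [Th, Proposition 4.10]. Define
$$\Phi(U)=\sum_{H_i\text{ finite}}[U_i]\in\overline K_0 .$$
Passing to common refinements shows that $\Phi$ is well defined and additive. It has the following properties.

**(a)** If $T$ acts trivially on $U'$, then $\Phi(U'\times U)=[U']\Phi(U)$.

**(b)** If $N$ is a representation of $T$, then $\Phi(N)\in\mathbb Z$. Indeed, $N$ is a union of coordinate tori, and the image of $T$ is a direct factor of each.

**(c)** Let $U$ be the total space of a $T$-vector bundle $N'\to O$, and let $N$ be a $T$-vector bundle on $U$. Then $\Phi(N)=\Phi(N|_O\oplus N')$.

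To see (c), refine a partition of $U$ until $N$ has the form $U_i\times(T\times_{H_i}N_u)$ over each piece. Thus $\Phi(N)$ depends only on the representations of the stabilizers $T_u$ on the fibres $N_u$. Since $T_u$ fixes the line through $u$ pointwise, these representations are the same for $N$ and for the pullback of $N|_O$.

**Proposition 8.** *Let $X$ be a smooth projective $G$-variety with an ample linearization, possibly twisted by a rational character. Let $N$ be a $T$-vector bundle on $X$. Then $\Phi(N|_{X^{ss}})$ lies in the subgroup $\mathcal M\subset\overline K_0$ generated by the components of $X^T$.*

*Proof.* We may assume that $X$ is connected. We use induction on $\dim X$, for all $G$ with maximal torus $T$.

By [Ki, §§12–13], the unstable locus is a disjoint union of strata $S_\beta=G\times_{P_\beta}Y_\beta^{ss}$ with the following description:

* $\beta$ is a rational cocharacter of $T$, with parabolic subgroup $P_\beta$.
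* $Z_\beta$ is a union of components of $X^\beta$ on which $\beta$ has nonzero weight on the line bundle.
* $Z_\beta^{ss}$ is the semistable locus for the centralizer of $\beta$, with a twisted linearization.
* $Y_\beta^{ss}\to Z_\beta^{ss}$ is the attracting set.

Cover $Z_\beta^{ss}$ by $T$-stable affine open sets. Over each, the attracting set is $T$-isomorphic to the attracting part of the normal bundle. To see this, split $I\to I/I^2$ equivariantly, where $I$ is the positive part of its $\beta$-graded coordinate ring.

The Bruhat decomposition of $G/P_\beta$ cuts $S_\beta$ into pieces $U_w\times wY_\beta^{ss}$, where each $U_w$ is a representation of $T$. By (c),
$$\Phi(N|_{S_\beta})=\sum_w\Phi\big((N\oplus N_w)|_{wZ_\beta^{ss}}\big)$$
for certain $T$-vector bundles $N_w$ on $wZ_\beta$. The components of $(wZ_\beta)^T$ are components of $X^T$. So induction gives
$$\Phi(N|_{X^{ss}})\equiv\Phi(N)\pmod{\mathcal M},\quad\text{provided that no }Z_\beta\text{ equals }X.\tag{19}$$

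If some $Z_\beta$ equals $X$, then $X^{ss}$ is empty and there is nothing to prove. It therefore suffices to show that $\Phi(N)\in\mathcal M$.

If $T$ acts trivially on $X$, then (a) and (b) show that $\Phi(N)$ is an integer multiple of $[X]$.

Otherwise the moment polytope of $T$ has positive dimension. Twist the linearization by a rational character of $T$ so that $0$ lies in the affine span of the polytope but outside the polytope. The $T$-semistable locus is then empty. A cocharacter acting trivially on $X$ has weight zero on the line bundle, so no $Z_\beta$ equals $X$. Now (19), applied to the group $T$, gives $\Phi(N)\in\mathcal M$. ∎

### Proof of Theorem B

Let $W$ be the Weyl group. The Bruhat decomposition gives $\Phi(G)=|W|$, so local triviality gives $\Phi(X^{ss})=|W|\,[X/\!/G]$. Proposition 8 with $N=0$ provides integers $n_F$ such that
$$|W|\,\delta_P(X/\!/G)=\sum_{F\subset X^T}n_F\,\delta_P(F).$$
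If $X$ satisfies $P$, the right side vanishes by Corollary D(2). ∎

### Proof of Theorem A

We may assume $V^{ss}\ne\emptyset$. The quotient $Y=V/\!/_\theta G$ is projective, and $V^{ss}\to Y$ is a principal $G$-bundle.

*Step 1: $Y$ is a quotient of projective space.* The ring of $\theta$-semi-invariants is finitely generated over $\mathbb C[V]^G=\mathbb C$. So there is an integer $d$ such that every semi-invariant of weight $m\theta$, with $m>0$, has degree less than $dm$.

Linearize $X=\mathbb P(V\oplus\mathbb C)$ by $\mathcal O(d)\otimes\theta$. The invariant sections of positive powers are the homogenizations of these semi-invariants, and they all vanish at infinity. Hence $X^{ss}=V^{ss}$. Since $\delta_P(X)=0$, Theorem B applies once we know that $G$ is special.

*Step 2: $G$ is special.* We use a loop-torsor argument familiar from the theory of essential dimension. Let $J\cong(\mathbb Z/p)^n$ be a subgroup of $G$. Identify it with the Galois group of
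$$K'=\mathbb C((t_1^{1/p}))\cdots((t_n^{1/p}))\quad\text{over}\quad K=\mathbb C((t_1))\cdots((t_n)),$$
and write ${}^av$ for the Galois action of $a\in J$.

By Hilbert's Theorem 90, the vectors $v\in V\otimes K'$ with ${}^av=av$ for all $a\in J$ form a $K$-structure. They are Zariski dense, so one of them is semistable. Its image in $Y$ is a $K$-point.

The map $V^{ss}(K)\to Y(K)$ is surjective, by induction on $n$. Indeed, a $K$-point of $Y$ extends over the last power series ring by properness. Its special point lifts by induction, and Hensel's lemma lifts the whole point.

Thus $v=gv_0$ with $v_0\in V^{ss}(K)$ and $g\in G(K')$. Freeness gives ${}^ag=ag$. Take the image of $g$ in the full flag variety of $G$, and specialize $t_n,\dots,t_1$ successively to zero. The result is a complex point fixed by $J$. So $J$ lies in a Borel subgroup, and hence in a torus.

We have shown that every elementary abelian subgroup of $G$ is toral. By [St, §2], $G$ has no torsion primes, which means that its derived group is a product of groups $SL_m$ and $Sp_{2m}$. These groups and tori are special, and an extension of special groups is special. Hence $G$ is special. ∎
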